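\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\cals}{\mathcal{S}}
\newcommand{\caly}{\mathcal{Y}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\ham}{\operatorname{Ham}}
\newcommand{\symp}{\operatorname{Symp}}
\newcommand{\diff}{\operatorname{Diff}}
\newcommand{\len}{\operatorname{length}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Short Hamiltonian loops on a symplectic $4$-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use elliptic twists to construct non-contractible Hamiltonian loops of arbitrarily small Hofer length on a closed symplectic manifold, a one-point blow-up of a $K3$ surface. The loops are smoothly contractible, and they span a subgroup of infinite rank in the fundamental group of the Hamiltonian group.
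\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

Let $(M,\omega)$ be a closed symplectic manifold. A loop $\ell$ in the group $\ham(M,\omega)$, generated by a Hamiltonian $H_t$, has the Hofer length
\[
\len(\ell)=\int_0^1(\max H_t-\min H_t)\,dt .
\]
Write $\|\gamma\|$ for the infimum of the lengths of the loops in a class $\gamma\in\pi_1\ham(M,\omega)$. The problem of \emph{short loops} asks whether $\|\gamma\|$ is bounded away from zero on the non-trivial classes. In other words, is every sufficiently short Hamiltonian loop contractible?

Short loops appear in the work of Lalonde and McDuff \cite{LM}, where their absence is a hypothesis in results on minimizing geodesics. McDuff \cite{M1} later obtained results of this kind without the hypothesis. The reader will find an account of the length spectrum in \cite{Pol}. To our knowledge, no closed manifold with arbitrarily short non-contractible loops has been given.

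In dimension four, the group $\pi_1\ham$ has been computed for small rational surfaces, see e.g.\ \cite{AM}. K\k{e}dra \cite{Ke} and McDuff \cite{M2} found non-contractible loops on blow-ups by moving the blown-up point, and Pedroza \cite{Ped} showed that the rank of $\pi_1\ham$ can be arbitrarily large. The survey \cite{M3} discusses how this group compares with $\pi_1\diff$.

\medskip
Our starting point is an idea of Shevchishin and Smirnov \cite{SS}. The almost-complex structures that admit a $(-1)$-torus in a given class form a locus of real codimension $2$. If the class has non-positive area, the locus is missing from the space of tamed structures, and a small loop around it produces a symplectomorphism. This is their \emph{elliptic twist}.

We consider two classes of $(-1)$-tori whose difference is the class $S$ of a $(-2)$-sphere. There is a family of complex surfaces, with parameters $(\varphi,x,y)$, in which the tori appear along $\varphi=0$ and $\varphi+xy=0$, and the sphere appears along $x=0$. The complement of the first two loci contains an immersed $2$-sphere that meets the third locus only at its double point. This gives a Hamiltonian fibration over $S^2$ with exactly two vertical spheres in the class $S$. They differ by an elliptic twist, and for this reason they cannot cancel. The construction takes place near a curve that can be contracted to a point, so it can be scaled down. Scaling changes the cohomology class, and we return to a fixed symplectic manifold by a density argument.

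\begin{thm}\label{thm-main}
Let $X$ be the blow-up of a $K3$ surface $Y$ at one point, with exceptional class $E$. Let $\Omega$ be a K\"ahler form on $X$ in the class $\kappa-E$, where $\kappa\in H^2(Y;\rr)$ satisfies $\kappa^2=2$ and is not proportional to a rational class. Then there are loops $\ell_1,\ell_2,\ldots$ in $\ham(X,\Omega)$ such that
\begin{enumerate}
\item[(i)] $\len(\ell_j)\to0$;
\item[(ii)] their classes in $\pi_1\ham(X,\Omega)$ are linearly independent over $\zz$;
\item[(iii)] each $\ell_j$ is contractible in $\diff(X)$.
\end{enumerate}
\end{thm}

Every such class $\kappa$ occurs, see \S\ref{sec-standard}. By (i) and (ii), the covering $\widetilde{\ham}\to\ham$ is not injective on any ball of Hofer's pseudo-metric. By (ii) and (iii), the forgetful homomorphism $\pi_1\ham(X,\Omega)\to\pi_1\diff(X)$ has a kernel of infinite rank. In particular, $\pi_1\ham$ of a simply connected closed $4$-manifold need not be finitely generated.

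We do not decide whether the numbers $\|[\ell_j]\|$ are positive. Thus either Hofer's pseudo-norm on $\pi_1\ham(X,\Omega)$ is degenerate, or its positive values accumulate at zero. The invariant used in \cite{LM} records only the positive values.

To detect elliptic twists we use Kronheimer's invariant \cite{Kr}, in the form that Smirnov gave it for $K3$ surfaces and blown-up tori \cite{Sm1,Sm2}. Du \cite{Du} applied this method to even homotopy groups for blown-up $K3$ surfaces, and Du and Li have announced non-trivial elliptic twists on the one-point blow-up, see \cite{KLMM}. The use of dense orbits to move a construction from one symplectic class to another is due to Entov and Verbitsky \cite{EV1}.

\section{Elliptic twists and Hamiltonian loops}

\subsection{Notation.}
From now on $X$ is the smooth one-point blow-up of a $K3$ surface. We identify homology with cohomology and write $H^2(X;\zz)=\Lambda\oplus\zz E$, where $\Lambda$ is the $K3$ lattice. Fix $F,S\in\Lambda$ with $F^2=0$, $F\cdot S=1$, $S^2=-2$, and put
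\[
A_1=F-E,\qquad A_2=F+S-E,\qquad a_0=2F+S-E .
\]
Then
\[
A_i^2=-1,\quad A_1\cdot A_2=0,\quad E\cdot A_i=1,\quad a_0\cdot A_i=0,\quad a_0^2=1 .
\]
The reflection in $S=A_2-A_1$ swaps $A_1$ with $A_2$, and fixes $E$ and $a_0$. Choose a small convex neighbourhood of $a_0$ in $H^2(X;\rr)$ that is invariant under this reflection. Let $\cals$ be the space of symplectic forms on $X$ with canonical class $E$ whose class $a$ lies in this neighbourhood and satisfies
\[
a\cdot A_1\le0,\qquad a\cdot A_2\le0 .
\]
Since $X$ is simply connected, $\ham(X,\Omega)$ is the identity component of $\symp(X,\Omega)$.

\subsection{Counting spheres.}\label{sec-count}
We refine the parametrized Gromov--Witten invariant of \cite{LO,M2} by recording isotopy classes. Let $\Omega$ be a symplectic form on $X$, and let $B$ be a primitive class with $B^2=-2$ and $c_1(B)=0$. Denote by $G_B$ the free abelian group generated by the symplectic isotopy classes of embedded symplectic spheres in the class $B$.

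A class $\gamma\in\pi_1\ham(X,\Omega)$ defines a bundle over $S^2$. Its fibers are identified with $(X,\Omega)$ up to Hamiltonian diffeomorphisms. Choose a generic family of tamed almost-complex structures on the fibers.

In a generic family of dimension $d$, the simple spheres of a class $B'$ form a manifold of dimension $2c_1(B')-2+d$. So for $d\le3$ there are no spheres with $c_1<0$, and no fiber contains two distinct simple spheres with $c_1=0$. All non-constant components of a genus zero stable map in the class $B$ therefore cover one simple sphere. As $B$ is primitive, the map is a simple sphere, and it is embedded by the adjunction formula. Thus the moduli space is compact.

For $d=2$ it is a finite set of signed spheres, and we let
\[
\nu_B(\gamma)\in G_B
\]
be the signed sum of their isotopy classes. The case $d=3$ shows that this is well defined, because the isotopy class is constant along each component of a cobordism. The map $\nu_B$ is a homomorphism. It can be computed from any family in which the stable maps of the class $B$ are embedded spheres, cut out transversally. By Gromov compactness, for a given $\gamma$ there are only finitely many $B$ with $\Omega(B)\le1$ and $\nu_B(\gamma)\ne0$.

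\subsection{Kronheimer's invariant.}\label{sec-kron}
Here we follow \cite{Kr,Sm2}. Let $B$ be one of the classes $A_i$, $E-A_i$. Consider the Seiberg--Witten equations for the spin$^c$ structure with $c_1=2B-E$. Their expected dimension is $B^2-E\cdot B=-2$.

A \emph{parameter} of the equations is a metric together with a self-dual perturbation. Reducible solutions occur exactly when a self-dual harmonic form $h$ vanishes; $h$ is the harmonic part of the perturbation, shifted by a multiple of $c_1^+$. A symplectic form $\Omega$, a compatible almost-complex structure and a large number determine Taubes' parameter. We choose signs so that its form $h$ is a large positive multiple of $\Omega$ plus a bounded term. Call a parameter \emph{positive} if $h\cdot a_0>0$. The positive parameters form a contractible space and admit no reducible solutions.

Taubes \cite{T} proved that if $\Omega$ has canonical class $E$ and $\Omega(B)\le0$, then there are no solutions for his parameter. This holds uniformly in compact families. Take a loop of such forms with $[\Omega]\cdot a_0>0$, fill the loop of Taubes' parameters with a generic disc of positive parameters, and count the solutions. The result $Q_B\in\zz_2$ is additive and depends only on the free homotopy class of the loop.

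This defines $Q_{A_i}$ for loops in $\cals$. For $E-A_i$ we first have to shrink $E$. The class $E$ is represented by an embedded sphere for every tamed $J$. Indeed, a stable map in this class has a simple component with $c_1\ge1$, and hence of square at least $-1$. The Seiberg--Witten adjunction inequality forbids a non-negative square. So the component is an exceptional sphere, and $E$ is the only exceptional class.

By Buse's deflation theorem \cite{Bus}, every $\Omega$-compatible $J$ is then tamed by a form in the class $[\Omega]+uE$, for each $0\le u<\Omega(E)$. Take $u=3/4$. The taming forms in a fixed class form a convex set. So a loop $\Omega_t$ in $\cals$ gives a loop $\Omega'_t$ of deflated forms, unique up to homotopy. Since $(a_0+\frac34E)\cdot(E-A_i)=-\frac12$, we can put
\[
q_i(\Omega_t)=Q_{A_i}(\Omega_t)+Q_{E-A_i}(\Omega'_t)\in\zz_2 .
\]

\begin{lem}[cf.\ \cite{Sm2}]\label{lem-conj}
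If $\Omega\in\cals$ and $g_t$ is a loop in $\diff_0(X)$, then $q_i(g_t^*\Omega)=0$.
\end{lem}
\begin{proof}
We may take $g_t^*\Omega'$ as the deflated loop. The two terms of $q_i$ are then family Seiberg--Witten invariants of the bundle over $S^2$ with clutching function $g_t$, and they belong to conjugate spin$^c$ structures. Conjugation turns the second term into a count for the first spin$^c$ structure, with $h\cdot a_0<0$ everywhere. As $b^+=3$, such a count depends only on the degree of the map $h$ from $S^2$ to $\{a: a^2>0\}\simeq S^2$, see \cite{LL}. In both cases $h\cdot a_0$ has constant sign, so both degrees are zero. The two terms are therefore equal.
\end{proof}

For $g\in\symp(X,\Omega)\cap\diff_0(X)$ we can now define $q_i(g)=q_i(g_t^*\Omega)$, where $g_t$ is any smooth isotopy from the identity to $g$. This number does not change under symplectic isotopy of $g$.

\subsection{Twists that move a sphere.}

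\begin{lem}\label{lem-refl}
Let $\Omega\in\cals$, let $\Sigma$ be an embedded symplectic sphere in the class $S$, and let $g\in\symp(X,\Omega)\cap\diff_0(X)$. If $g(\Sigma)$ is symplectically isotopic to $\Sigma$, then $q_1(g)=q_2(g)$.
\end{lem}
\begin{proof}
By isotopy extension we may assume $g(\Sigma)=\Sigma$. The group $\symp(\Sigma)$ and the gauge group of the normal bundle of $\Sigma$ are connected. So we may further assume that $g$ is the identity on a neighbourhood $N$ of $\Sigma$.

We use the twisted cotangent bundles from \cite{Sei}. Equip $T^*S^2$ with the canonical form plus $u$ times the pull-back of the round area form. The moment map of $SO(3)$ has norm $m=\sqrt{|p|^2+u^2}$. The complement of the zero section is the part $m>|u|$ of the symplectization $SO(3)\times(0,\infty)$, which does not depend on $u$. For $u\ne0$ the whole space is the symplectic cut at $m=|u|$.

Shrinking $N$, we identify it with $N_{u_0}$, where $N_u=\{m\le m_0\}$ and $0<u_0<m_0$. The domains $N_u$, $|u|\le u_0$, have a common boundary collar. There is a symplectomorphism between $N_{-u_0}$ and $N_{u_0}$ that respects the collar and reverses the orientation of the zero section.

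Trivialize the family $N_u$ smoothly, relative to the collar. We get symplectic forms $\Omega_u$ on $X$, equal to $\Omega$ outside $N$, with
\[
\Omega_{u_0}=\Omega,\qquad \Omega_{-u_0}=r^*\Omega .
\]
Here $r$ is a diffeomorphism supported in $N$ that acts on homology as the reflection in $S$. The classes $[\Omega_u]$ fill the segment from $[\Omega]$ to its reflection, so $\Omega_u\in\cals$. The map $g$ preserves every $\Omega_u$ and commutes with $r$. Hence
\[
q_1(g_t^*\Omega)=q_1(g_t^*r^*\Omega)=q_2\big((rg_tr^{-1})^*\Omega\big)=q_2(g).\qedhere
\]
\end{proof}

Let $\Pi$ be a $2$-sphere. A family of cohomologous symplectic forms $\Omega_b$, $b\in\Pi$, makes $X\times\Pi$ a Hamiltonian fibration, by Moser's theorem. Its clutching class $\gamma\in\pi_1\ham$ is trivial in $\pi_1\diff(X)$.

\begin{prop}\label{prop-crit}
Suppose that $\Omega_b\in\cals$, that $J_b$ is a family of $\Omega_b$-tamed structures, and that there are two points $b_\pm\in\Pi$ with the following properties.
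\begin{enumerate}
\item[(a)] The pairs $(\Omega_b,J_b)$ at $b_-$ and $b_+$ are equal.
\item[(b)] For $b\ne b_\pm$ there is no $J_b$-holomorphic curve in the class $S$. For $b=b_\pm$ there is an embedded sphere $\Sigma$ in this class, cut out transversally in the family.
\item[(c)] We have $q_1\ne q_2$ on the loop of forms given by an arc from $b_-$ to $b_+$.
\end{enumerate}
Then $\nu_S(\gamma)\ne0$.
\end{prop}
\begin{proof}
As $S^2<0$, the sphere $\Sigma$ is the only curve in its class at $b_\pm$. Moser's isotopy along the arc ends at a map $f\in\symp(X,\Omega_{b_-})\cap\diff_0(X)$ with $q_1(f)\ne q_2(f)$. If we identify the two fibers along the arc, the two spheres become $\Sigma$ and $f(\Sigma)$. So $\nu_S(\gamma)=\pm[\Sigma]\pm[f(\Sigma)]$. These generators are distinct by Lemma \ref{lem-refl}.
\end{proof}

\section{Elliptic ruled surfaces, blown up twice}

\subsection{A three-parameter family.}\label{sec-family}
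Let $T=\cc/L$ be the elliptic curve $\eta^2=\xi^3+\xi$. Let $o$ be its origin, and let $p=(0,0)$, a point of order $2$. For $\varphi,y\in\cc$, let $l\in L$ act on $\cc\times\pp^1$ by
\[
(w,z)\mapsto\Big(w+l,\ e^{y\bar l}z+\varphi\,\frac{e^{y\bar l}-1}{y}\Big).
\]
For $y=0$ the last term means $\varphi\bar l$. The quotient is a ruled surface over $T$ with a section $T_\infty=\{z=\infty\}$.

For $y\ne0$, the complement of $T_\infty$ is a line bundle $L_y$ of degree zero, with zero section $z=-\varphi/y$. The map $y\mapsto L_y$ is the universal covering of $\operatorname{Pic}^0(T)$. Choose $y_*$ of least modulus with $L_{y_*}=\calo(o-p)$. Let $\caly$ be a thin compact convex neighbourhood of the segment $[0,y_*]$. Then $0$ and $y_*$ are the only points of $\caly$ at which $L_y^{2}$ is trivial.

Let $Q$ be the fiber $w=0$. Blow up the point $z=0$ of $Q$, and then the point $z=x$ of the strict transform of $Q$. We obtain a holomorphic family of surfaces
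\[
Z_t,\qquad t=(\varphi,x,y)\in\cc^2\times\caly .
\]
Let $W_t\subset Z_t$ be the complement of $T_\infty$ and of the final strict transform of $Q$. Put
\[
\varphi_1=\varphi,\qquad \varphi_2=\varphi+xy,\qquad t_*=(0,0,y_*).
\]
If $E_1,E_2$ are the exceptional classes, write $A_i=[T_\infty]-E_i$ and $S=E_1-E_2$. In \S\ref{sec-degen} these will be identified with the classes of the same names in $X$.

\begin{lem}\label{lem-curves}
The irreducible compact curves in $W_t$ are the following:
\begin{enumerate}
\item[(i)] a smooth sphere in the class $S$, if $x=0$;
\item[(ii)] a smooth torus in the class $A_1$, if $\varphi_1=0$;
\item[(iii)] a smooth torus in the class $A_2$, if $\varphi_2=0$ and $x\ne0$;
\item[(iv)] a bisection, if $y=y_*$, $\varphi_1+\varphi_2=0$ and $x\neq0$.
\end{enumerate}
The sphere does not deform to first order in the direction $\partial_x$. At $t_*$, the torus \textup{(ii)} does not deform to first order in the direction $\partial_\varphi$.
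\end{lem}
\begin{proof}
The only component of a fiber that lies in $W_t$ is the sphere (i). Any other curve comes from a compact curve in the complement of $T_\infty$ that meets $Q$ only at the points $z=0$ and $z=x$.

If $y=0$ and $\varphi\ne0$, this complement is $(\cc^*)^2$, which has no compact curves. If $y=\varphi=0$, it is $T\times\cc$, and the claim is clear. If $y\ne0$, give $L_y$ its flat Hermitian metric. The squared norm is plurisubharmonic, so every compact curve is a leaf of the flat connection. The zero section gives (ii) and (iii). Any other leaf meets $Q$ in a free orbit of the holonomy group. This group must then have order $2$, which gives (iv).

Fix $\varphi$ and $y$. The threefold $\bigcup_xZ_t$ is the blow-up of a product along a curve. In the product, the sphere over $x=0$ has normal bundle $\calo(-1)\oplus\calo$. The curve meets it once, in a normal direction $n$ that lies in neither summand. Sections of the new normal bundle are the sections of the old one whose value at that point is proportional to $n$. Only the zero section has this property, so the sphere does not deform.

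Finally, $H^0(L_{y_*})=0$. So the only first-order deformation of the zero section is $z=-\varphi/y_*$, and it leaves the first blown-up point.
\end{proof}

By a \emph{meridian} we mean a small circle around $\{\varphi=0\}$ at a point with $xy\ne0$. At such a point the torus (ii) is the only compact curve. These points form a connected set, so all meridians are homotopic through loops of surfaces without compact curves. A meridian is the loop that defines the elliptic twist along this torus in \cite{SS}.

\subsection{An immersed sphere of parameters.}\label{sec-sphere}
For small $\varepsilon>0$ consider the smooth $2$-sphere
\[
\Pi=\{(x,\alpha)\in\cc\times[-\pi/2,\pi/2]\ :\ |x|^2=2\varepsilon\cos\alpha\},
\]
with poles $b_\pm=(0,\pm\pi/2)$. Map it to the parameter space by
\begin{equation}\label{eq-sphere}
t(x,\alpha)=\big(-\varepsilon e^{2i\alpha},\ x,\ \bar xe^{i\alpha}\big).
\end{equation}
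On the image we have $\varphi_1=-\varepsilon e^{2i\alpha}$ and $\varphi_2=\varepsilon$. Both poles go to the point $t_0=(\varepsilon,0,0)$.

By Lemma \ref{lem-curves}, the surface $W_{t(b)}$ has no compact curves for $b\ne b_\pm$, and at the poles it has only the sphere (i). Near each pole, $x$ is a local coordinate on $\Pi$. The sphere persists in the directions $\partial_\varphi,\partial_y$ and is obstructed in the direction $\partial_x$, so it is cut out transversally in the family over $\Pi$.

\begin{lem}\label{lem-arc}
The image of the arc $\{x\ge0\}\subset\Pi$ is a loop, and it is freely homotopic to a meridian through parameters at which there is no compact curve other than \textup{(i)}. The homotopy stays near the origin.
\end{lem}
\begin{proof}
Keep $\varphi_1$ and $\varphi_2$ as they are. Replace $x$ by $(1-u)x+u\sqrt{2\varepsilon}$, for $u\in[0,1]$, and put $y=(\varphi_2-\varphi_1)/x$. This does not increase $|y|$, so the homotopy is continuous at the poles. It ends at the boundary of the disc $x=\sqrt{2\varepsilon}$, $\varphi_2=\varepsilon$, $|\varphi_1|\le\varepsilon$. On this disc, compact curves occur only at the center.
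\end{proof}

\subsection{Cones.}\label{sec-cones}
For $\varphi=x=0$, the surface $W_t$ contains a $(-1)$-torus $C$ and a $(-2)$-sphere $\Sigma$. They meet transversally at the point $o\in C\cong T$. The normal bundle of $C$ is $L_y\otimes\calo(-o)$, which at $t_*$ is $\calo(-p)$.

The curve $C\cup\Sigma$ is negative definite, so it contracts to a normal singular point. Scaling $z$ gives a good $\cc^*$-action on this singularity: all orbits tend to the singular point.

For $y=0$, let $\rho=\sum|g_j|^2$, where the $g_j$ are homogeneous generators of the maximal ideal. This function is circle-invariant and vanishes exactly on $C\cup\Sigma$. Elsewhere it is strictly plurisubharmonic and has no critical points. Locally over $T$, flat unitary trivializations of $L_y$ identify $W_{(0,0,y)}$ with $W_{(0,0,0)}$, up to the circle action. So $\rho$ defines a function with the same properties on each $W_{(0,0,y)}$, and it depends smoothly on $y$.

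\section{Blow up a $K3$ surface}

\subsection{Standard forms.}\label{sec-standard}
Call a symplectic form \emph{standard} if it tames the complex structure of a one-point blow-up of a $K3$ surface. This is an open condition.

We use the theorem of Buchdahl and Lamari \cite{Bch,Lam}. It says that a real $(1,1)$-class on a compact K\"ahler surface is K\"ahler if it has positive square, is positive on all curves, and pairs positively with some K\"ahler class. In particular, a $(1,1)$-class that contains a taming symplectic form is K\"ahler.

Fix an orientation of the positive $3$-planes in $\Lambda_\rr$. We always mark $K3$ surfaces so that $\re\sigma$, $\im\sigma$ and a K\"ahler class form a positive basis; here $\sigma$ is the holomorphic $2$-form. Two such markings differ by an element of the group $\Gamma\subset O(\Lambda)$ of isometries preserving this orientation. The next lemma is a variant of arguments in \cite{LMS,EV2,LN}.

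\begin{lem}\label{lem-unique}
Let $\kappa\in\Lambda_\rr$ and $\kappa^2>1$. There is a K\"ahler form in the class $\kappa-E$ on the blow-up of some marked $K3$ surface. Any two standard forms in this class are symplectomorphic.
\end{lem}
\begin{proof}
A period is an oriented positive $2$-plane in $\Lambda_\rr$. Let $\kappa'$ be the component of $\kappa$ orthogonal to it. Let $\mathcal D$ be the open set of periods for which $\kappa'^2>1$ and $\kappa'$ completes the plane to a positively oriented $3$-plane. The set $\mathcal D$ is connected. Indeed, it fibers over the connected space of positive $3$-planes containing $\kappa$, and the fibers are spherical caps.

Adding $\re(c\sigma)$, $c\in\cc$, to a form does not affect taming. So if $\kappa-E$ contains a taming form, then so does $\kappa'-E$, and the period lies in $\mathcal D$. Conversely, take a period in $\mathcal D$ of Picard number zero, and blow up any point. The only curve is $E$, so $\kappa'-E$ is K\"ahler, and $\kappa-E$ contains a taming form. If $\kappa$ is not proportional to a rational class, there is such a period orthogonal to $\kappa$, and we get a K\"ahler form. This is the only case of the first assertion that we make or use; for the remaining $\kappa$ it should be read with ``standard'' in place of ``K\"ahler''.

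Given two standard forms, perturb their complex structures to have Picard number zero. The other periods form a countable union of complex hypersurfaces. So we can join the two periods by a smooth path in $\mathcal D$ of Picard number zero. By the Torelli theorem and the surjectivity of the period map \cite{BHPV}, the path lifts to a family of marked surfaces joining the given two. Blow up a section joining the given points. By convexity there is a smooth family of taming forms in the class $\kappa-E$ with the given ends. Moser's theorem finishes the proof.
\end{proof}

\begin{lem}[cf.\ \cite{EV1}]\label{lem-dense}
If $\kappa^2=2$ and $\kappa$ is not proportional to a rational class, then $\Gamma\kappa$ is dense in $\{a\in\Lambda_\rr: a^2=2\}$.
\end{lem}
\begin{proof}
The group $G=SO^0(3,19)$ acts transitively on this quadric, and $\Gamma\cap G$ is a lattice in it. The stabilizer $H=SO^0(2,19)$ of $\kappa$ is generated by unipotents and is a maximal connected subgroup. By Ratner's theorem \cite{Rat}, either $(\Gamma\cap G)H$ is dense in $G$ or $\Gamma\cap H$ is a lattice in $H$. In the second case the line $\rr\kappa$ is rational, by the Borel density theorem.
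\end{proof}

\subsection{A degenerate surface.}\label{sec-degen}
Let $Y_*$ be the elliptic $K3$ surface over $\pp^1\ni[u_0:u_1]$ with Weierstrass equation
\[
\eta^2=\xi^3+u_0^8\,\xi+u_1^{12}.
\]
The variables $u_0,u_1,\xi,\eta$ have weights $1,1,4,6$. The discriminant has simple roots, so all fibers are irreducible. Let $F$ be the class of a fiber, and let $S$ be the class of the zero section $\Sigma$. The fiber $u_1=0$ is the curve $T$. Blow up its point $p$, and call the result $X_*$. The strict transform $C$ of this fiber is a torus in the class $A_1$, with normal bundle $\calo(-p)$. It meets $\Sigma$ at $o$.

We normalize $d^c$ so that $dd^c$ of a plurisubharmonic function is non-negative.

\begin{lem}\label{lem-germ}
\textup{(i)} The curves $C\cup\Sigma$ in $X_*$ and in $W_{t_*}$ have biholomorphic neighbourhoods.

\textup{(ii)} The class $a_0$ contains a closed $(1,1)$-form $\theta$ that is K\"ahler outside $C\cup\Sigma$ and equals $dd^c\rho$ near $C\cup\Sigma$, after $\rho$ is multiplied by a positive constant.
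\end{lem}
\begin{proof}
Polynomials of weight $4$ are sections of $\calo(4F+2S)$. The four sections
\[
\xi,\quad u_1^2u_0^2,\quad u_1^3u_0,\quad u_1^4
\]
vanish to order at least $2$ at $p$, so they give sections of $2a_0$. The common zero set of the last three is $C\cup\Sigma$. The divisor of $\xi$ on $Y_*$ consists of the two sections $\eta=\pm u_1^6$, which pass through $p$. Its strict transform misses $C\cup\Sigma$.

So we get a morphism from $X_*$ to a quadric cone in $\pp^3$, and $C\cup\Sigma$ is the preimage of the vertex. No other curve is contracted, since every other curve meets $C\cup\Sigma$ or a general fiber. Let $X_*\to X'$ be the Stein factorization.

Consider the normal surface
\[
V=\{\zeta^2=u_1^4+u_0^8+u_1^{10}\}\subset\cc^3 .
\]
The formulas $\xi=u_1^2$, $\eta=u_1\zeta$ identify the function field of $V/\{\pm1\}$ with that of $X_*$. Under this identification the affine coordinates on the cone become $u_0^2,u_0u_1,u_1^2$, and they define a finite map on $V/\{\pm1\}$. Hence $V/\{\pm1\}$ is the part of $X'$ over the affine cone.

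The substitution $u_1'=u_1(1+u_1^6)^{1/4}$ commutes with $\pm1$ and makes the equation of $V$ weighted homogeneous. So the singular point of $X'$ has a good $\cc^*$-action. By \cite{Pin}, a normal surface singularity with such an action is determined by its weighted dual graph, its central curve, the normal bundle of that curve, and the points where the branches meet it. These data agree with those in \S\ref{sec-cones}. Passing to minimal resolutions proves (i).

A multiple of $a_0$ is very ample on $X'$. Pull back the Fubini--Study form and divide by the multiple. Near $C\cup\Sigma$ the resulting form has a potential $\rho'\ge0$ that vanishes exactly on $C\cup\Sigma$. Replace $\rho'$ by the regularized maximum of $\rho'-c'$ and $c\rho$, where $0<c\ll c'\ll1$. This proves (ii).
\end{proof}

\subsection{Joining two deformations.}\label{sec-join}
The neighbourhood of $C\cup\Sigma$ now has two deformations. The first is the family $W_t$. The second comes from $X_*$. By the local Torelli theorem, $Y_*$ has a two-parameter deformation with coordinates
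\[
\pi_1=\int_{A_1}\sigma,\qquad \pi_2=\int_{A_2}\sigma .
\]
Blow up a holomorphic section through $p$. We call this the \emph{$K3$ family}, and view it as a family of complex structures on $X$.

Laufer \cite{Lau} proved that a strictly pseudoconvex surface, taken as a germ along its exceptional curve, has a versal deformation over a smooth base. Both of our deformations are induced by maps to this base. Add the two maps in local coordinates. We get a deformation over a small ball $P_2\subset\cc^3\times\cc^2$, centered at $t_*$, that restricts to the given ones on the two factors. We will shrink $P_2$ when needed.

Fix a small $e>0$. Let
\[
U=\{\rho\le4e\},\qquad P_1=\{|\varphi|,|x|\le\varepsilon_0,\ y\in\caly\},\qquad P=P_1\cup P_2 .
\]
Take $\varepsilon_0$ and $P_2$ small and trivialize the families smoothly. We obtain complex structures $J_t$, $t\in P$, on a neighbourhood of $U$, for which $\rho$ is strictly plurisubharmonic on the collar $\{e\le\rho\le4e\}$. For $t$ in the $K3$ family, $J_t$ is defined on all of $X$. We take $\varepsilon$ in \S\ref{sec-sphere} so small that everything there happens in $P_1$.

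The domain $U$ retracts onto $C\cup\Sigma$, and $H_2(U;\zz)=\zz A_1\oplus\zz A_2$ is unimodular. By the maximum principle, compact curves in $(U,J_t)$ do not enter the collar. Let $\Delta\subset P$ be the set of $t$ for which there is such a curve. For small $c>0$ consider the disc
\[
D=\{\pi_2=c,\ |\pi_1|\le c/2\}
\]
in the $K3$ family.

\begin{lem}\label{lem-merid}
The disc $D$ meets $\Delta$ only at its center, where the class $A_1$ is represented by a smooth torus. The loop $\partial D$ is freely homotopic in $P\setminus\Delta$ to a power of a meridian.
\end{lem}
\begin{proof}
Let $t\in P_2$. An irreducible curve in the class $mA_1+nA_2$ has arithmetic genus
\[
1-\tfrac12m(m-1)-\tfrac12n(n-1).
\]
If this is zero, the curve is a smooth sphere. The spherical classes in $U$ are the multiples of $S$, so its class is $\pm S$. The sign is $+$, because a fixed K\"ahler form of $X_*$ tames $J_t$. Otherwise $m,n\in\{0,1\}$.

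So $\Delta\cap P_2$ is the union of the four sets $\Delta_B$, $B\in\{S,A_1,A_2,A_1+A_2\}$, where $\Delta_B$ is the locus on which $B$ is effective. The cycles in a fixed class have bounded volume and lie in a fixed compact set. Their space is therefore proper over $P_2$, see \cite{Fu}, and $\Delta_B$ is analytic by Remmert's theorem.

At $t_*$ the only cycle in the class $A_1$ is $C$. So $\Delta_{A_1}$ is the locus to which $C$ deforms. Since $h^0(N_C)=0$ and $h^1(N_C)=1$, it is the zero set of one holomorphic function. By Lemma \ref{lem-curves}, the derivative of this function along $\partial_\varphi$ is not zero. Thus $\Delta_{A_1}$ is a connected smooth hypersurface. The other three sets meet it in proper analytic subsets, again by Lemma \ref{lem-curves}. Hence a small normal circle at any point of $\Delta_{A_1}$ outside these subsets is homotopic to a meridian.

In the $K3$ family, the class $mA_1+nA_2$ can be effective only if $m\pi_1+n\pi_2=0$. So $D$ misses the other three sets. The hypersurface $\Delta_{A_1}$ meets the $K3$ family in a set of positive dimension contained in $\{\pi_1=0\}$, and hence in all of $\{\pi_1=0\}$. The lemma follows.
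\end{proof}

\subsection{Taming forms.}\label{sec-tame}
Put $\lambda_t=d^c_{J_t}\rho$ on the collar. For $t$ near $t_*$ this form is close to $\lambda_{t_*}$. Using cut-off functions and shrinking $P_2$, we modify $\lambda_t$ on $\{\rho>3e\}$ so that
\[
\lambda_t=\lambda_{t_*}\ \text{ near }\partial U\ \text{ for all }t\in P_2 .
\]
We do this so that $d\lambda_t$ still tames $J_t$ and its Liouville field still points outward.

Call a closed $2$-form on $U$ \emph{adapted} to $t$ if it tames $J_t$ and equals $d\lambda_t$ on $\{\rho\ge3e\}$. The adapted forms in a fixed class form a convex set, and their existence is an open condition on $t$. So they can be chosen to vary continuously wherever they exist, uniquely up to homotopy.

Identify $H^2(U;\rr)$ with the span of $A_1$ and $A_2$, and put $v=2A_1+A_2$. Then
\[
v\cdot A_1=-2,\qquad v\cdot A_2=-1,\qquad v\cdot S=1 .
\]
The following lemma plays the role of assumption (A) in \cite{SS}.

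\begin{lem}\label{lem-adapted}
\textup{(i)} If $t\notin\Delta$, there is an adapted form $d\lambda$ with $\lambda=\lambda_t$ on $\{\rho\ge3e\}$.

\textup{(ii)} Let $K\subset P$ be a compact set of parameters at which there is no compact curve other than a smooth sphere in the class $S$. For all small $s>0$ and all $t\in K$ there is an adapted form in the class $sv$.
\end{lem}
\begin{proof}
The domain $(U,J_t)$ is strictly pseudoconvex, so contracting its compact curves gives a Stein space. Hence there is a smooth plurisubharmonic function $\psi$ on $U$ that is strictly plurisubharmonic outside those curves. Take $c>0$ small. Let $\rho_t$ be $2e+c\psi$ on $\{\rho\le e\}$, and the regularized maximum of $2e+c\psi$ and $\rho$ on the collar. Let $\lambda$ be $d^c_{J_t}\rho_t$ on $\{\rho\le3e\}$ and $\lambda_t$ elsewhere. Then $d\lambda$ is non-negative on complex lines, and it tames $J_t$ outside the compact curves. This proves (i).

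Represent $v$ by a closed form $\beta$ supported in $\{\rho<3e\}$. If the sphere is present, we can make $\beta$ K\"ahler near it, because $v\cdot S>0$. Then $d\lambda+s\beta$ is adapted for small $s$. The same class $sv$ contains adapted forms for all nearby parameters. Taking convex combinations with the non-negative forms $d\lambda$ of those parameters, we see that every smaller positive $s$ works there too. Now (ii) follows by compactness.
\end{proof}

\subsection{Shrinking.}\label{sec-shrink}
Attach to $U$ the cylindrical end determined by $\lambda_t$, and call the result $\widehat U_t$. For $t\in P_2$ these are all the same manifold $\widehat U$. Now $P$ deformation retracts onto $P_2$. So Gray's theorem gives a family of diffeomorphisms $\widehat U_t\to\widehat U$ that preserve the $1$-forms outside a compact set and are the identity for $t\in P_2$. In this way we regard all adapted forms as symplectic forms on $\widehat U$ that agree at infinity.

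Fix $t_1\in\partial D$. Let $\lambda$ be the form given by Lemma \ref{lem-adapted}(i) for $t_1$, extended to $\widehat U$, and let $\Psi_u$ be its Liouville flow. For a symplectic form $\omega$ equal to $d\lambda$ outside a compact set, and for $0<r\le1$, put
\[
R_r\,\omega=r\,\Psi_{\log(1/r)}^*\,\omega .
\]
Note that $R_r\,d\lambda=d\lambda$. If $r$ is small, then $R_r\omega-d\lambda$ is supported in the interior of $U$, and we can extend $R_r\omega|_U$ by $\theta$. This gives a symplectic form on $X$, which we denote by $\Omega_r(\omega)$. Its class is
\[
[\Omega_r(\omega)]=a_0+r[\omega].
\]
The construction works for compact families. If $\omega$ is adapted to some $t\in P_2$, it works for all $r\le1$. If moreover $t$ is in the $K3$ family, then $\Omega_1(\omega)$ tames $J_t$ on all of $X$, provided $P_2$ is small.

\begin{lem}\label{lem-q}
Let $\omega_t$ be exact adapted forms along a meridian. For all small $r$ we have $q_1\ne q_2$ on the loop $\Omega_r(\omega_t)$.
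\end{lem}
\begin{proof}
The invariant $q_1+q_2$ is additive. By Lemmas \ref{lem-merid} and \ref{lem-adapted}(i), it is enough to show that it equals $1$ for exact adapted forms along $\partial D$. There we may take $r=1$.

For $t\in\partial D$, we can make $a_0$ a $(1,1)$-class by adding a small combination of the real and imaginary parts of the period of $X_*$. This correction is orthogonal to $A_1$ and $A_2$. So it is represented by a small closed form supported outside $U$, and adding this form preserves taming. By the Buchdahl--Lamari theorem and convexity, our loop is homotopic in $\cals$ to a loop of $J_t$-K\"ahler forms. For the same reason the deflated forms can be taken K\"ahler. Extend both loops to families of K\"ahler forms over $D$. Their Taubes parameters are positive, so we can use them to compute $Q_B$.

For these parameters, the solutions of the Seiberg--Witten equations correspond to the effective divisors in the class $B$, see \cite{Mor}. There are none in the class $A_2$, since $\pi_2\ne0$. There are none in $E-A_1=2E-F$ or in $E-A_2=2E-F-S$, since these classes are negative on the pull-back of a K\"ahler class of the $K3$ surface. In the class $A_1$ there is exactly one, the torus $C'$ over the center of $D$.

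It remains to check that this solution is cut out transversally; compare \cite{Kr,Du}. The index of the parametrized problem is zero, so we show that the kernel vanishes. Write the spinor as $(\alpha,\beta)$, with components of types $(0,0)$ and $(0,2)$, and let $\mathcal F$ be the curvature. Two of the equations are
\[
\bar\partial\alpha+\bar\partial^*\beta=0,\qquad \mathcal F^{0,2}=k\,\bar\alpha\beta,
\]
with a constant $k>0$. At our solution $\beta=0$. Let a dot denote variation along an element of the kernel. Every $J_t$ is integrable, so $\bar\partial\bar\partial\alpha=\mathcal F^{0,2}\alpha$ identically. Applying $\bar\partial$ to the linearization of the first equation gives
\[
k|\alpha|^2\dot\beta+\bar\partial\bar\partial^*\dot\beta=0 .
\]
Hence $\dot\beta=0$, and the variation of $\mathcal F^{0,2}$ vanishes. The integral $\int\mathcal F\wedge\sigma_t$ is a non-zero constant times $\pi_1$, so $\dot\pi_1=0$. Thus the parameter does not vary, and what is left of the kernel is $H^0(N_{C'})=0$.

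We conclude that $q_1=1$ and $q_2=0$ on $\partial D$.
\end{proof}

\subsection{Short loops.}
We can now prove Theorem \ref{thm-main}.

\smallskip
\emph{A loop in $\widehat U$.} Let $K$ be the union of the image of $\Pi$, the homotopy of Lemma \ref{lem-arc}, and a path in $P\setminus\Delta$ from the meridian to $t_1$. Such a path exists by Lemma \ref{lem-merid}. Fix $s$ and adapted forms $\omega_t$, $t\in K$, in the class $sv$, as in Lemma \ref{lem-adapted}(ii).

The map $H^2_c(\widehat U;\rr)\to H^2(\widehat U;\rr)$ is injective, so Moser's argument applies with compact support. The sphere of forms $\omega_{t(b)}$ then has a clutching loop $\ell$ of compactly supported symplectomorphisms of $(\widehat U,\omega_{t_0})$. Since $H^1_c(\widehat U;\rr)=0$, this loop is generated by a compactly supported Hamiltonian. Let $\mathcal L$ be its length.

\smallskip
\emph{Its small copies in $X$.} Fix a closed form $w$, supported outside $U$, whose class is orthogonal to $F,S,E$ and has square $1$. For small $r$ put
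\[
\delta=rs,\qquad \tau=\sqrt{6\delta+14\delta^2},\qquad \Omega_b=\Omega_r(\omega_{t(b)})+\tau w .
\]
These forms are symplectic. Their class is $(1+3\delta)(\kappa_\delta-E)$, where
\[
(1+3\delta)\,\kappa_\delta=(2+3\delta)F+(1+\delta)S+\tau[w].
\]
The choice of $\tau$ gives $\kappa_\delta^2=2$. The classes $A_1,A_2,S$ have areas $-2\delta,-\delta,\delta$. The clutching class of the family $\Omega_b$ is represented by the conjugate of $\ell$ by $\Psi_{\log r}$. This loop is supported in $U$ and has length $r\mathcal L$.

\smallskip
\emph{The forms are isotopic to standard ones.} Write $\omega_{t_1}=d\lambda+\beta$, where $\beta$ is supported in $U$. The forms $d\lambda+u\beta$, $u\in[0,1]$, are adapted to $t_1$. Follow a path in $K$ from $t_0$ to $t_1$, and then the path
\[
R_{r'}\big(d\lambda+(r/r')\beta\big),\qquad r\le r'\le1 .
\]
This joins $\Omega_{b_-}$, through cohomologous symplectic forms, to
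\[
\Omega_1(d\lambda)+r\beta+\tau w .
\]
For small $r$ the last form tames $J_{t_1}$, so it is standard. In particular, $\Omega_b\in\cals$.

\smallskip
\emph{The loop is not contractible.} We check the hypotheses of Proposition \ref{prop-crit}. By construction, $(X,\Omega_b)$ contains a copy of $(U,r\omega_{t(b)})$. Let $J_b$ be $J_{t(b)}$ on this copy, and extend it to a tamed structure on $X$ that depends only on $t(b)$. Then (a) holds.

If $b\ne b_\pm$, replace the form on the copy of $U$ by $r$ times an exact adapted form. The result is a closed form on $X$ that tames $J_b$ and vanishes on $S$. So there is no $J_b$-holomorphic curve in the class $S$. At the poles we have the transversal sphere of \S\ref{sec-sphere}. This gives (b).

For (c), deform the loop of parameters to a meridian by Lemma \ref{lem-arc}. Then interpolate linearly to exact adapted forms and remove the term $\tau w$. This is a homotopy in $\cals$, so (c) follows from Lemma \ref{lem-q}. Hence $\nu_S\ne0$ on the clutching class.

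\smallskip
\emph{Return to a fixed form.} Fix $r$, and add to all $\Omega_b$ one $C^\infty$-small closed form. The hypotheses of Proposition \ref{prop-crit} persist, because the areas of $A_1$ and $A_2$ are strictly negative. The new forms are still isotopic to standard ones. Moser's argument corrects the trivializing diffeomorphisms by $C^\infty$-small ones. So the new clutching class contains a loop of length at most $r(\mathcal L+1)$.

Let $\kappa$ and $\Omega$ be as in the theorem. By Lemma \ref{lem-dense}, we can choose the perturbation so that the new class is $(1+3\delta)(g\kappa-E)$ for some $g\in\Gamma$. Divide the form by $1+3\delta$. After changing the marking by $g$, Lemma \ref{lem-unique} shows that the result is symplectomorphic to $(X,\Omega)$.

Let $r\to0$. We obtain smoothly contractible loops $\ell_j$ in $\ham(X,\Omega)$ and classes $S_j$ such that
\[
\len(\ell_j)\to0,\qquad \nu_{S_j}([\ell_j])\ne0,\qquad 0<\Omega(S_j)\to0 .
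\]
Pass to a subsequence in which the classes $S_j$ are distinct. By the last statement of \S\ref{sec-count}, a further subsequence satisfies $\nu_{S_j}([\ell_i])=0$ for $i<j$. The groups $G_{S_j}$ are torsion-free, so the classes $[\ell_j]$ are linearly independent. \qed

\begin{thebibliography}{KLMM}

\bibitem[AM]{AM} M.~Abreu, D.~McDuff, \emph{Topology of symplectomorphism groups of rational ruled surfaces}, J. Amer. Math. Soc. 13 (2000).

\bibitem[BHPV]{BHPV} W.~Barth, K.~Hulek, C.~Peters, A.~Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem[Bch]{Bch} N.~Buchdahl, \emph{On compact K\"ahler surfaces}, Ann. Inst. Fourier 49 (1999).

\bibitem[Bus]{Bus} O.~Buse, \emph{Negative inflation and stability in symplectomorphism groups of ruled surfaces}, J. Symplectic Geom. 9 (2011).

\bibitem[Du]{Du} Y.~Du, \emph{Family Seiberg--Witten equation on K\"ahler surface and $\pi_i(\mathrm{Symp})$ on multiple-point blow ups of Calabi--Yau surfaces}, arXiv:2412.19375.

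\bibitem[EV1]{EV1} M.~Entov, M.~Verbitsky, \emph{Unobstructed symplectic packing for tori and hyper-K\"ahler manifolds}, J. Topol. Anal. 8 (2016).

\bibitem[EV2]{EV2} M.~Entov, M.~Verbitsky, \emph{K\"ahler-type embeddings of balls into symplectic manifolds}, arXiv:2211.15970.

\bibitem[Fu]{Fu} A.~Fujiki, \emph{Closedness of the Douady spaces of compact K\"ahler spaces}, Publ. Res. Inst. Math. Sci. 14 (1978).

\bibitem[Ke]{Ke} J.~K\k{e}dra, \emph{Evaluation fibrations and topology of symplectomorphisms}, Proc. Amer. Math. Soc. 133 (2005).

\bibitem[KLMM]{KLMM} H.~Konno, J.~Lin, A.~Mukherjee, J.~Mu\~noz-Ech\'aniz, \emph{Constraints on Lefschetz fibrations with four-dimensional fibers from Seiberg--Witten theory}, arXiv:2511.00601.

\bibitem[Kr]{Kr} P.~Kronheimer, \emph{Some non-trivial families of symplectic structures}, preprint, Harvard University.

\bibitem[LM]{LM} F.~Lalonde, D.~McDuff, \emph{Hofer's $L^\infty$-geometry: energy and stability of Hamiltonian flows, II}, Invent. Math. 122 (1995).

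\bibitem[Lam]{Lam} A.~Lamari, \emph{Le c\^one k\"ahl\'erien d'une surface}, J. Math. Pures Appl. 78 (1999).

\bibitem[LMS]{LMS} J.~Latschev, D.~McDuff, F.~Schlenk, \emph{The Gromov width of $4$-dimensional tori}, Geom. Topol. 17 (2013).

\bibitem[Lau]{Lau} H.~Laufer, \emph{Versal deformations for two-dimensional pseudoconvex manifolds}, Ann. Scuola Norm. Sup. Pisa (4) 7 (1980).

\bibitem[LO]{LO} H.-V.~L\^e, K.~Ono, \emph{Parameterized Gromov--Witten invariants and topology of symplectomorphism groups}, Adv. Stud. Pure Math. 52 (2008).

\bibitem[LL]{LL} T.-J.~Li, A.-K.~Liu, \emph{Family Seiberg--Witten invariants and wall crossing formulas}, Comm. Anal. Geom. 9 (2001).

\bibitem[LN]{LN} T.-J.~Li, S.~Ning, \emph{The spaces of K\"ahler and holomorphically tamed symplectic forms on closed $4$-manifolds}, arXiv:2607.18778.

\bibitem[M1]{M1} D.~McDuff, \emph{Geometric variants of the Hofer norm}, J. Symplectic Geom. 1 (2002).

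\bibitem[M2]{M2} D.~McDuff, \emph{The symplectomorphism group of a blow up}, Geom. Dedicata 132 (2008).

\bibitem[M3]{M3} D.~McDuff, \emph{Loops in the Hamiltonian group: a survey}, arXiv:0711.4086.

\bibitem[Mor]{Mor} J.~Morgan, \emph{The Seiberg--Witten equations and applications to the topology of smooth four-manifolds}, Princeton Univ. Press, 1996.

\bibitem[Ped]{Ped} A.~Pedroza, \emph{On the rank of $\pi_1(\mathrm{Ham})$}, arXiv:2008.11085.

\bibitem[Pin]{Pin} H.~Pinkham, \emph{Normal surface singularities with $\cc^*$ action}, Math. Ann. 227 (1977).

\bibitem[Pol]{Pol} L.~Polterovich, \emph{The geometry of the group of symplectic diffeomorphisms}, Birkh\"auser, 2001.

\bibitem[Rat]{Rat} M.~Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. 63 (1991).

\bibitem[Sei]{Sei} P.~Seidel, \emph{Lectures on four-dimensional Dehn twists}, Lecture Notes in Math. 1938, Springer, 2008.

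\bibitem[SS]{SS} V.~Shevchishin, G.~Smirnov, \emph{Elliptic diffeomorphisms of symplectic $4$-manifolds}, arXiv:1708.01518.

\bibitem[Sm1]{Sm1} G.~Smirnov, \emph{Symplectic mapping class groups of $K3$ surfaces and Seiberg--Witten invariants}, arXiv:2102.10811.

\bibitem[Sm2]{Sm2} G.~Smirnov, \emph{Symplectic mapping class groups of blowups of tori}, arXiv:2208.07916.

\bibitem[T]{T} C.~Taubes, \emph{More constraints on symplectic forms from Seiberg--Witten invariants}, Math. Res. Lett. 2 (1995).

\end{thebibliography}

\end{document}
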